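\documentclass[11pt]{amsart}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ddc}{{\rm dd^c}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\PSH}{{\rm PSH}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ii}{\sqrt{-1}}

\begin{document}
\title{The generic region of an arbitrary degeneration of Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe the Ricci-flat metrics of an arbitrary sequence of polarized Calabi--Yau $n$-folds of bounded degree, outside sets of arbitrarily small volume. The curvature is uniformly bounded there. After unwrapping $m$ small circles, the metrics subconverge smoothly to the product of a flat $\C^m$ and a quasi-projective Ricci-flat manifold of dimension $n-m$. The pointed Gromov--Hausdorff limits are products $\R^m\times Z$ with $Z$ compact. This covers all intermediate complex structure limits. We also prove the metric SYZ conjecture on a full neighborhood of any large complex structure point, for families with any number of parameters.
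\end{abstract}
\maketitle

\section{Introduction}

There is a large literature on the behavior of Ricci-flat K\"ahler metrics when the complex structure degenerates, including \cite{GW00,KS01,RZ11,DS14,BJ17,SZ19,HSVZ22,Li23,Li25}. For a polarized family of $n$-folds over the punctured disk, the collapse is governed by the dimension $m$ of the essential skeleton. Li and Tosatti \cite{LT24} proved sharp diameter bounds, and Han \cite{Han26} recently obtained diameter bounds and Gromov--Hausdorff precompactness along the K\"ahler--Ricci flows joining the Fubini--Study metrics to the Ricci-flat ones. These estimates leave open what the metrics look like.

One expects that most of the manifold is a bundle of small $m$-tori over a space that is locally the product of $\R^m$ with a Calabi--Yau space of dimension $n-m$; see \cite[Section 5.4]{Li23}. The case $m=0$ is settled by \cite{RZ11,DS14}. The case $m=n$ is the setting of the metric SYZ conjecture \cite{SYZ96}, which Li \cite{Li26} proved using non-Archimedean pluripotential theory and the valuatively independent bases of Blum and Liu \cite{BL26}. For $0<m<n$ the picture has been confirmed in special cases, notably for K3 surfaces \cite{HSVZ22} and for transverse families $\{F_0\cdots F_m+tF=0\}$ in Fano manifolds \cite{SZ19,Li25,LT25}. We prove this local product structure for every $m$, and for sequences that need not lie in a one-parameter family.

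The first part of the paper is an estimate on a single K\"ahler manifold. We write $\ddc=\frac{\ii}{2\pi}\partial\bar\partial$.

\begin{theorem}\label{thm_trace}
Let $(X,\omega)$ be a compact K\"ahler manifold of dimension $n$ with ${\rm Ric}(\omega)\geq0$, and let $\mu=\omega^n/\int_X\omega^n$. Let $H$ be an ample line bundle and $A>0$ a number such that $A[\omega]-c_1(H)$ is nef. Let $\sigma_0,\dots,\sigma_n$ be nonzero sections of $H$, let $D$ be the union of their zero sets, and put $z_j=\sigma_j/\sigma_0$. Given $\beta_1,\dots,\beta_n\in(0,1]$, define on $X\setminus D$
\[
\theta_j=\beta_j^{-1}\ddc\log\big(1+|z_j|^{2\beta_j}\big),\qquad \theta=\theta_1+\dots+\theta_n.
\]
Then for every $0<\delta<\frac1{2nA}$ there is a function $v\geq0$, continuous on $X\setminus D$, such that $-v\in\PSH(X,\omega)$,
\begin{align}
\mu\{v>0\}&\leq 2n^2A\delta,\label{contact}\\
\tr_\omega\theta&\leq \frac{3n^2}{\delta}\,e^{3v/\delta}\quad\text{on }X\setminus D.\label{trace}
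\end{align}
\end{theorem}

\begin{remark}
The constants do not depend on the $\beta_j$. The form $\theta_j$ is pulled back from a sphere of area one with two cone points of angle $2\pi\beta_j$. For small $\beta_j$, the middle of this sphere is a nearly flat cylinder of length about $\beta_j^{-1/2}$ and circumference about $\beta_j^{1/2}$. This is the shape of a collapsing direction of a Calabi--Yau metric.
\end{remark}

The second part of the paper concerns Calabi--Yau manifolds, by which we mean connected projective manifolds with trivial canonical bundle. If $L$ is ample on such an $X$, we let $\omega$ be the Ricci-flat K\"ahler form in $c_1(L)$ \cite{Yau78}, and we put $\mu=\omega^n/L^n$. We do not rescale, so over the disk our metrics are $|\log|t||$ times those of \cite{Han26}. For a holomorphic form $\Omega$ of top degree, $|\Omega|^2$ denotes the associated volume form.

\begin{theorem}\label{thm_curv}
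For all $n,V$ and $\epsilon>0$ there is $C=C(n,V,\epsilon)$ such that every polarized Calabi--Yau $n$-fold $(X,L)$ with $L^n\leq V$ satisfies
\[
\mu\big\{p\in X:\ |{\rm Rm}(\omega)|\leq C\text{ on }B_\omega(p,C^{-1})\big\}\geq1-\epsilon.
\]
\end{theorem}

For $n=2$ this follows from the $\epsilon$-regularity theorem of Cheeger and Tian \cite{CT06}, which is special to real dimension four. Our main result identifies the geometry of the region of bounded curvature.

\begin{theorem}\label{thm_structure}
Let $(X_i,L_i)$ be polarized Calabi--Yau $n$-folds with $L_i^n$ bounded. After passing to a subsequence, there are an integer $0\leq m\leq n$ and finitely many projective manifolds $E$ of dimension $n-m$, each with a nonzero holomorphic top form $\Omega_E$, with the following property.

For every $\epsilon>0$ there are sets $G_i\subset X_i$ with $\liminf\mu_i(G_i)\geq1-\epsilon$ such that every sequence $p_i\in G_i$ has a subsequence satisfying {\rm(i)} and {\rm(ii)} below. Here $Z^\circ$ is a dense Zariski open subset of one of the $E$, and $\omega_Z$ is a K\"ahler form on $Z^\circ$ with $\omega_Z^{n-m}=c\,|\Omega_E|^2$ for a constant $c>0$.
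\begin{enumerate}[label={\rm(\roman*)}]
\item There are local biholomorphisms $\pi_i$ to $X_i$, defined on open sets that exhaust $\C^m\times Z^\circ$, and points $e_i\to e\in Z^\circ$ with $\pi_i(0,e_i)=p_i$, such that
\[
\pi_i^*\omega_i\longrightarrow\ii\sum_{j,k=1}^m g_{jk}\,d\zeta_j\wedge d\bar\zeta_k+\omega_Z\qquad\text{in }C^\infty_{\rm loc}(\C^m\times Z^\circ).
\]
The matrix $(g_{jk})$ is constant, real and positive definite. The map $\pi_i$ is the quotient by a lattice in $\ii\,\R^m$ whose generators tend to zero.
\item The metric completion $Z$ of $(Z^\circ,\omega_Z)$ is compact, and $(X_i,\omega_i,p_i)$ converges to $\R^m\times Z$ in the pointed Gromov--Hausdorff topology.
\end{enumerate}
If the $X_i$ are fibers $X_{t_i}$, $t_i\to0$, of a polarized meromorphic degeneration over the disk, then $m$ is the dimension of its essential skeleton.
\end{theorem}

The manifolds $E$ are strata of the central fiber of a semistable model, and the $\pi_i$ are explicit logarithmic coordinates; see \eqref{pi}.

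Finally, consider an algebraic family of polarized Calabi--Yau $n$-folds over a quasi-projective variety $S$, and a projective compactification $\bar S$. We call $s_0\in\bar S\setminus S$ a \emph{large complex structure point} if the family is maximally degenerate (that is, $m=n$) along every germ of algebraic curve through $s_0$ with generic point in $S$. Suppose that $\bar S$ is smooth, the boundary has normal crossings, and the local monodromies on $H^n$ are unipotent with logarithms $N_l$. Then the condition says that $(\sum N_l)^n\neq0$, by \cite{CK82} and \cite[Section 4.1]{NX16}.

\begin{theorem}\label{thm_SYZ}
Let $s_0$ be a large complex structure point and let $\epsilon>0$. There is a neighborhood of $s_0$ in $\bar S$ such that, for every $s\in S$ in this neighborhood, an open subset of $X_s$ of measure at least $1-\epsilon$ is fibered by special Lagrangian $n$-tori.
\end{theorem}

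When $S$ is a curve this is the theorem of \cite{Li26,BL26}, of which we obtain a new proof without non-Archimedean pluripotential theory. In general the $n$ circles can shrink at unrelated rates, which does not happen along a curve.

\begin{remark}
Theorem \ref{thm_structure} describes the metric at the scale of the fiber $Z$. We do not prove that $Z$ is homeomorphic to a projective variety. Nor do we relate $(g_{jk})$ and $\omega_Z$ to the non-Archimedean Calabi--Yau potential; in the cases they treat, \cite{Li26} and \cite{LT25} do give this relation. The phase of the tori in Theorem \ref{thm_SYZ} is only asserted to be locally constant.
\end{remark}

The proofs proceed as follows. Theorem \ref{thm_trace} bounds the metric by the exponential of a function $v$ that vanishes on most of $X$. In logarithmic coordinates centered at a typical point, a high power of this exponential is integrable away from an analytic set, and a local regularity theorem for the Monge--Amp\`ere equation gives smooth convergence. A heat flow argument then shows that the logarithmic coordinates have parallel gradients in the limit. The special Lagrangian tori are obtained by perturbation.

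\section{Estimates for the trace}\label{sec_trace}

This section proves Theorem \ref{thm_trace}. We use the Chern--Lu inequality with a singular barrier, in the manner of Tsuji \cite{Tsu88}. The barrier is a plurisubharmonic envelope, and the orthogonality property of envelopes forces it to vanish on a large set. The non-Archimedean form of this last observation appears in \cite{BFJ15} and is an important step in \cite{Li26}.

\subsection{The envelope}
Fix a smooth Hermitian metric on $H$ with curvature form $\alpha$, and set
\[
\chi_j=\beta_j^{-1}\log\big(|\sigma_0|^{2\beta_j}+|\sigma_j|^{2\beta_j}\big),\qquad \lambda_j=\log\big(|\sigma_0||\sigma_j|\big),\qquad \varphi=\sum_{j=1}^n(\chi_j+\lambda_j).
\]
The functions $\chi_j$ and $\lambda_j$ are $\alpha$-psh, and in particular bounded above. On $X\setminus D$ they are smooth, with $\alpha+\ddc\chi_j=\theta_j$ and $\alpha+\ddc\lambda_j=0$. Moreover $\varphi\to-\infty$ along $D$.

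Let $\omega_\delta=\omega-2n\delta\alpha$. Its class is $(1-2nA\delta)[\omega]$ plus a nef class. Hence it is a K\"ahler class, and
\begin{equation}\label{volume}
\int_X\omega_\delta^n\geq(1-2n^2A\delta)\int_X\omega^n.
\end{equation}
Define
\[
\psi=\sup\{u\in\PSH(X,\omega_\delta):u\leq-\delta\varphi\},\qquad v=-\delta\varphi-\psi\geq0.
\]
The competitors $u$ are uniformly bounded above on an open set, so they are all bounded above on $X$ by one constant $M$. Choose a smooth function on $X$ that equals $-\delta\varphi$ where $-\delta\varphi\leq M+1$ and exceeds $M$ elsewhere. It has the same envelope and the same contact set as $-\delta\varphi$.

We may therefore apply the regularity theorem for envelopes of smooth functions in a K\"ahler class \cite{Ber19,Tos18}. It says that $\psi$ is a continuous $\omega_\delta$-psh function, that the form $\omega_\delta-\delta\ddc\varphi=\omega-\delta\theta$ is semipositive on the contact set $\{v=0\}$, and that
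\[
(\omega_\delta+\ddc\psi)^n=\mathbf 1_{\{v=0\}}\,(\omega-\delta\theta)^n.
\]
Since $\theta\geq0$, the right side is at most $\mathbf 1_{\{v=0\}}\omega^n$. Integrating and using \eqref{volume} gives \eqref{contact}. Also $-v=\psi+\delta\varphi$ is $\omega$-psh on $X$, and
\begin{equation}\label{current}
\omega-\ddc v\geq\delta\theta\qquad\text{on }X\setminus D.
\end{equation}

\subsection{The maximum principle}
Fix $j$ such that $z_j$ is not constant, and write $\beta=\beta_j$ and $\tau=\tr_\omega\theta_j$. We have
\begin{equation}\label{theta}
\theta_j=\frac{\beta|z_j|^{2\beta}}{(1+|z_j|^{2\beta})^2}\cdot\frac{\ii}{2\pi}\,\frac{dz_j}{z_j}\wedge\frac{d\bar z_j}{\bar z_j}.
\end{equation}
The logarithm of the first factor has $\ddc$ equal to $-2\beta\theta_j$. Since ${\rm Ric}(\omega)\geq0$, the logarithm of the norm of a holomorphic $1$-form is subharmonic. Therefore
\begin{equation}\label{CL}
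\tr_\omega\ddc\log\tau\geq-2\tau
\end{equation}
at the points of $X\setminus D$ where $\tau>0$.

Consider $Q=\log\tau-3v/\delta$. The Wronskian $W=\sigma_0\,d\sigma_j-\sigma_j\,d\sigma_0$ is a holomorphic $1$-form on $X$ with values in $H^{\otimes2}$. By \eqref{theta}, $\tau$ is a constant multiple of $e^{(2\beta-2)\lambda_j-2\beta\chi_j}|W|^2$. Thus
\[
Q={\rm const}+\log|W|^2+(1+2\beta)\lambda_j+(3-2\beta)\chi_j+3\sum_{k\neq j}(\chi_k+\lambda_k)+\frac3\delta\psi .
\]
Every term is bounded above, and at each point of $D$ some $\lambda_k$ tends to $-\infty$. So $Q$ attains its maximum at a point $x_0\notin D$ with $\tau(x_0)>0$.

Up to a constant, the smooth function $-\frac\delta3\log\tau$ touches $-v$ from above at $x_0$. By \eqref{current}, this implies $\omega-\frac\delta3\ddc\log\tau\geq\delta\theta_j$ at $x_0$. Taking the trace and using \eqref{CL}, we get
\[
n+\tfrac23\delta\,\tau(x_0)\geq\delta\,\tau(x_0).
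\]
Hence $\tau(x_0)\leq3n/\delta$. Since $v(x_0)\geq0$, it follows that $Q\leq\log(3n/\delta)$ everywhere. Summing over $j$ gives \eqref{trace}, and Theorem \ref{thm_trace} is proved. \qed

\section{Uniform curvature estimate on the generic region}\label{sec_curv}

Here we prove Theorem \ref{thm_curv} and the convergence statement in Theorem \ref{thm_structure}. We first show that almost all of the volume lies in finitely many logarithmic charts. For one-parameter families this is the computation of Boucksom and Jonsson \cite{BJ17}. We then apply Theorem \ref{thm_trace} in these charts. Constants denoted by $c$ or $C$ are positive and independent of $i$.

\subsection{Logarithmic charts}\label{sec_charts}
Let $(X_i,L_i)$ be as in Theorem \ref{thm_structure}. By \cite{KM83}, after passing to a subsequence, a fixed multiple of $L_i$ embeds the $X_i$ as points of one Hilbert scheme. Take a minimal closed subvariety that contains infinitely many terms of the sequence, and discard the other terms. Every proper closed subset of this subvariety then contains only finitely many terms.

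We use the semistable reduction theorem of Adiprasito, Liu and Temkin \cite{ALT18}: after an alteration of the base, a smooth projective family agrees over a dense open set with a semistable morphism of smooth projective varieties. Lift the sequence to the new base and pass to a convergent subsequence. We arrive at the following situation.
\begin{itemize}
\item $\cX\to\mathbb B$ is a projective morphism from a complex manifold to a polydisk with coordinates $(t_1,\dots,t_r,t')$, where $r\geq0$. The preimage of $\{t_1\cdots t_r=0\}$ has simple normal crossings, and the fibers over $\mathbb B^\circ=\{t_1\cdots t_r\neq0\}$ are Calabi--Yau manifolds.
\item Near each point of the central fiber $\cX_0$ there are coordinates $(z_{lj},w,t')$ with $t_l=\prod_jz_{lj}$ for $1\leq l\leq r$.
\item $X_i$ is the fiber over $s_i\in\mathbb B^\circ$, and $s_i\to0$.
\end{itemize}
For a degeneration over the disk, \cite{KKMS73} gives the same situation with $r=1$.

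Fix a sufficiently ample line bundle $H$ on $\cX$ and a K\"ahler form $\kappa\in c_1(H)$. Since ampleness is a Zariski open condition, there is $A$ such that $AL_i-H|_{X_i}$ is ample for all large $i$.

\begin{lemma}\label{charts}
After passing to a subsequence, there are an integer $m$ and finitely many connected compact submanifolds $E\subset\cX_0$ of dimension $n-m$ with the following data. Each $E$ has a holomorphic top form $\Omega_E$ without zeros on a dense Zariski open set $E^\circ$. It also comes with an open polytope $\Pi\subset(0,1)^m$, numbers $T_1,\dots,T_m$ that depend on $i$ and tend to infinity, sections $\sigma_0,\dots,\sigma_n$ of $H$, and open sets $U_i^E\subset X_i$ on which these sections have no zeros. Put $z_j=\sigma_j/\sigma_0$, and $\xi_j=-T_j^{-1}\log|z_j|$ for $j\leq m$. Then:
\begin{enumerate}[label={\rm(\alph*)}]
\item For each $i$ the sets $U_i^E$ are disjoint, and $\sum_E\mu_i(U_i^E)\to1$.
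\item There is a holomorphic map $q:U_i^E\to E^\circ$ such that $(z_1,\dots,z_m,q)$ identifies $U_i^E$ with
\[
\{z\in(\C^*)^m:\xi(z)\in\Pi_i\}\times K_i,
\]
where the open sets $\Pi_i$ and $K_i$ increase to $\Pi$ and $E^\circ$. The $\kappa$-distance from $p$ to $q(p)$ tends to zero uniformly. The functions $z_{m+1},\dots,z_n$ satisfy $z_j\circ q=z_j$, and they are nonvanishing local coordinates at every point of $E^\circ$.
\item On $U_i^E$, a holomorphic volume form $\Omega_i$ of $X_i$ with $|\Omega_i|^2=\omega_i^n$ is given by
\[
\Omega_i=h_i\,\frac{dz_1}{\sqrt{T_1}\,z_1}\wedge\dots\wedge\frac{dz_m}{\sqrt{T_m}\,z_m}\wedge q^*\Omega_E,
\]
where the holomorphic functions $h_i$ converge uniformly to a nonzero constant.
\end{enumerate}
The integer $m$ is the dimension of the essential skeleton of the family over a general curve through $0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the total volume.} Shrink $\mathbb B$ and choose a section $\Omega$ of $K_{\cX/\mathbb B}$ without zeros over $\mathbb B^\circ$. Its divisor is $\sum a_FF$, where $F$ runs over the components of the divisors $\{t_l=0\}\subset\cX$. We may assume that every $F$ meets $\cX_0$. After multiplying $\Omega$ by powers of the $t_l$, we may also assume that for each $l$ the smallest $a_F$ with $F\subset\{t_l=0\}$ is zero.

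A \emph{stratum} $E$ is a connected component of the intersection of $\cX_0$ with a collection of divisors $F$, of which $m_l+1\geq1$ lie in $\{t_l=0\}$ for each $l$. It is smooth of dimension $n-\sum m_l$. Call it \emph{balanced} if for each $l$ these $m_l+1$ divisors have a common coefficient $a_l(E)$. With $\ell_l=-\log|t_l|$, the \emph{weight} of a balanced stratum is
\[
\mathsf w_E(\ell)=\prod_{l=1}^r e^{-2a_l(E)\ell_l}\,\ell_l^{m_l}.
\]

Consider a coordinate polydisk centered at $x\in\cX_0$. There $\Omega$ is a unit times $\prod z_{lj}^{a_{lj}}\,d\log z\wedge dw$, where one $z_{lj}$ is omitted from $d\log z$ for each $l$. In the variables $u_{lj}=-\log|z_{lj}|$, the mass of $|\Omega|^2$ on the part of a fiber inside the polydisk is comparable to
\begin{equation}\label{local_mass}
\prod_{l=1}^r\int_{\{u_{lj}\geq0,\ \sum_ju_{lj}=\ell_l\}}e^{-2\sum_ja_{lj}u_{lj}}\,du .
\end{equation}
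This is comparable to the weight of the balanced stratum $E_x$ through $x$ that is cut out, for each $l$, by the $z_{lj}$ with minimal $a_{lj}$. Every balanced stratum is of the form $E_x$. So for $s\in\mathbb B^\circ$ near $0$,
\[
\log\int_{X_s}|\Omega|^2=\Phi(\ell)+O(1),\qquad \Phi=\max_E\log\mathsf w_E .
\]
Pass to a subsequence along which each ratio $\mathsf w_E(\ell(s_i))/\int_{X_i}|\Omega|^2$ converges. Call $E$ \emph{dominant} if the limit is positive. The dominant strata will be the manifolds in the lemma.

\emph{Step 2: the dominant strata.} By Griffiths' positivity theorem \cite{Gri70}, $-\log\int_{X_s}|\Omega|^2$ is plurisubharmonic on $\mathbb B^\circ$. Averaging over the arguments of the $t_l$, we see that $\Phi$ is at bounded distance from a concave function of $\ell$ on a region $\{\ell_l\geq C\text{ for all }l\}$.

For each $l$, some component of $\cX_0$ has $a_l=0$. So $\Phi$ is bounded below on every ray along which only $\ell_l$ increases, and the concave function is nondecreasing in $\ell_l$. In particular, halving $\ell_l$ raises $\Phi$ by at most a constant. On the other hand, halving $\ell_l$ multiplies $\mathsf w_E$ by $2^{-m_l}e^{a_l(E)\ell_l}$. Since $\ell_l(s_i)\to\infty$, a dominant stratum has $a_l(E)=0$ for all $l$.

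Let $E$ be dominant, and let $F\subset\{t_l=0\}$ meet $E$ without containing it. Then $a_F>0$, since otherwise a component of $E\cap F$ would have weight $\ell_l\mathsf w_E$. Hence the Poincar\'e residue $\Omega_E$ of $\Omega$ is holomorphic on $E$, and it vanishes only along such divisors $F$.

If $r\leq1$, the weights show directly that the dominant strata are those with $a_l=0$ and maximal codimension. If $r>1$ the family is algebraic, and we restrict it to a general algebraic curve through $0$ on which each $t_l$ has a simple zero. The restricted family is toroidal. Its essential skeleton is the union of the cells of those strata on which $\Omega$ does not vanish identically \cite{BM19}, and the cell of a stratum has dimension $\sum m_l$. By the last paragraph, dominant strata give maximal cells. The essential skeleton is a pseudo-manifold with boundary \cite[Section 4.1]{NX16}, so all maximal cells have the same dimension $m$.

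\emph{Step 3: the charts.} Let $E$ be dominant. For each $l$, omit one of the divisors in $\{t_l=0\}$ that contain $E$, and call the remaining ones $F_1,\dots,F_m$. If $F_j\subset\{t_l=0\}$, write $l(j)=l$ and $T_j=\ell_l(s_i)$. Let
\[
\Pi=\Big\{\xi:\ \xi_j>0\text{ for all }j,\ \ \sum_{l(j)=l}\xi_j<1\text{ for all }l\Big\}.
\]
Choose the sections so that, at a general point of $E$, the section $\sigma_0$ does not vanish, $\sigma_j$ is an equation of $F_j$ for $1\leq j\leq m$, and $z_{m+1},\dots,z_n$ are nonvanishing coordinates on $E$. Let $E^\circ$ be a Zariski open set where this holds and which meets no other divisor $F$.

The omitted divisors have equations $t_l/\prod_{l(j)=l}z_j$. These functions, together with $z_1,\dots,z_n$ and $t'$, are local coordinates on $\cX$ at each point of $E^\circ$. They therefore identify a neighborhood of $E^\circ$ in $\cX$ with a neighborhood of $E^\circ\times\{0\}$ in $E^\circ\times\C^{m+\dim\mathbb B}$. Let $q$ be the projection to $E^\circ$.

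For $\Pi'\Subset\Pi$ and $K\Subset E^\circ$, all normal coordinates tend to zero on the subset $\{\xi\in\Pi',\,q\in K\}$ of $X_i$. So (b) holds on this subset for large $i$. Statement (c) holds there by the definition of the residue, because $\mathsf w_E=T_1\cdots T_m$. The subsets belonging to different $E$ are eventually disjoint.

It remains to bound the mass outside these subsets. A coordinate polydisk at $x$ has $\mu_i$-measure tending to zero unless $E_x$ is dominant. Suppose it is. By \eqref{local_mass}, $\mu_i$ is then bounded on the polydisk by a constant times the product of a smooth measure on $E_x$, Lebesgue measure in $\xi\in\Pi$, and Lebesgue measure in the angles. Replacing the polydisk coordinates by the $z_j$ changes $\xi$ by $o(1)$ over compact subsets of $E_x^\circ$. So the omitted mass is as small as we wish when $\Pi'$, $K$ and then $i$ are large. Letting $\Pi_i$ and $K_i$ increase slowly enough proves the lemma.
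\end{proof}

For $p\in U_i^E$ define, in the coordinates of Lemma \ref{charts}(b),
\begin{equation}\label{pi}
\pi_p(\zeta,e)=\big(z_1(p)\exp(\sqrt{T_1}\,\zeta_1),\dots,z_m(p)\exp(\sqrt{T_m}\,\zeta_m),\,e\big).
\end{equation}
Its domain is the set of $(\zeta,e)\in\C^m\times E^\circ$ for which the right side lies in $U_i^E$. It is a local biholomorphism with $\pi_p(0,q(p))=p$, and it has period $2\pi\ii/\sqrt{T_j}$ in $\zeta_j$. We pull back measures by $\pi_p$ locally and extend them by zero outside the domain.

If $\xi(p_i)$ stays in a compact subset of $\Pi$, the domains of the $\pi_{p_i}$ exhaust $\C^m\times E^\circ$. As maps to $\cX$, the $\pi_{p_i}$ then converge locally uniformly to the projection onto $E^\circ$. In particular $\pi_{p_i}^*\kappa\to\kappa_E:=\kappa|_E$ locally smoothly. We write $B_R$ for the ball of radius $R$ about $0$ in $\C^m$.

\subsection{Smooth convergence at typical points}
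The local analysis rests on two known results. We normalize Lelong numbers so that $\log|\zeta|^2$ has Lelong number one at the origin.
\begin{enumerate}[label={\rm(\Alph*)}]
\item (Skoda; Demailly--Koll\'ar \cite[Theorem 0.2]{DK01}.) Suppose that psh functions $\psi_i$ converge in $L^1_{\rm loc}$ to a psh function whose Lelong number at a point is less than $1/b$. Then the $e^{-b\psi_i}$, for $i$ large, are bounded in $L^1$ on a neighborhood of that point.
\item (B\l ocki--Dinew \cite{BD11}.) Let $u$ be a smooth psh function on a ball in $\C^n$ with $\det(u_{j\bar k})=f>0$, and let $p>n(n-1)$. Then on a smaller ball $\Delta u$ is bounded in terms of $n$, $p$, the two balls, $\|\Delta u\|_{L^p}$, $\inf f$ and $\|f\|_{C^2}$.
\end{enumerate}
The auxiliary measures $\nu_i'$ in the next statement will be chosen in Section \ref{sec_product}.

\begin{proposition}\label{convergence}
Let $\nu_i'$ be positive measures on $X_i$ with bounded total mass, and let $\epsilon>0$. There are sets $G_i\subset\bigcup_EU_i^E$ with $\liminf\mu_i(G_i)\geq1-\epsilon$ and the following property. Every sequence $p_i\in G_i$, with $i$ in an infinite set, has a subsequence that belongs to a single $E$ and satisfies, with $\pi_i=\pi_{p_i}$:
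\begin{enumerate}[label={\rm(\roman*)}]
\item $\xi(p_i)$ converges in $\Pi$, and $q(p_i)$ converges to a point $e$ of a dense Zariski open set $Z^\circ\subset E^\circ$;
\item $\pi_i^*\omega_i$ converges in $C^\infty_{\rm loc}(\C^m\times Z^\circ)$ to a K\"ahler form $\omega_\infty$, which is invariant under $\ii\,\R^m$ and satisfies $\omega_\infty^n=c\,|d\zeta_1\wedge\dots\wedge d\zeta_m\wedge\Omega_E|^2$;
\item $\sup_i\pi_i^*\nu_i'(B_R\times E^\circ)<\infty$ for every $R$.
\end{enumerate}
\end{proposition}

\begin{proof}
It is enough to treat one $E$ and to discard a set of measure at most $\epsilon$ from $U_i=U_i^E$.

\emph{Step 1: the sets $G_i$.} Apply Theorem \ref{thm_trace} on $X_i$ to the sections of Lemma \ref{charts}. Take $\beta_j=1/T_j$ for $j\leq m$ and $\beta_j=1$ for $j>m$; the number $\delta$ will be fixed below. We obtain a form $\theta$, a function $v_i$ and a closed positive current $\eta_i=\omega_i-\ddc v_i$. Put
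\[
\nu_i=\nu_i'+\mathbf 1_{X_i\setminus D}\,(\omega_i+\eta_i)\wedge(\theta+\kappa)^{n-1}.
\]
The form $\theta+\kappa$ is the restriction of a closed positive current in $(n+1)c_1(H)$. The mass of a non-pluripolar product in K\"ahler classes is at most the intersection number \cite[Theorem 1.16]{BEGZ10}. Since $AL_i-H$ is ample, we get $\nu_i(X_i)\leq C$ with $C$ independent of $\delta$.

Let $\lambda$ be the Haar measure on $(\C^*)^m$ that pulls back to Lebesgue measure under $\zeta\mapsto(\exp(\sqrt{T_j}\zeta_j))_j$. Then $\lambda\{\xi\in\Pi'\}=(2\pi)^m|\Pi'|$. By Lemma \ref{charts}(c),
\begin{equation}\label{measure}
\mu_i=(c+o(1))\,\lambda\times|\Omega_E|^2\qquad\text{on }U_i.
\end{equation}
So we can fix $\Pi'\Subset\Pi$ and a nonempty open set $K\Subset E^\circ$ such that, for large $i$, the complement of $\{\xi\in\Pi',\,q\in K\}$ in $U_i$ has measure at most $\epsilon/2$.

The map $\pi_p$ depends only on $z=(z_1(p),\dots,z_m(p))$. For a positive measure $\nu$ on $U_i$ and Borel sets $B\subset\C^m$ and $K'\subset E^\circ$, Fubini's theorem gives
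\begin{equation}\label{fubini}
\int\pi_p^*\nu(B\times K')\,d\lambda(z)\leq|B|\;\nu(q^{-1}K').
\end{equation}
Given $M\geq1$ and $0<\rho<1$, let $G_i$ be the set of $p\in U_i$ with $\xi(p)\in\Pi'$, $q(p)\in K$ and
\begin{align}
\pi_p^*\nu_i(B_R\times E^\circ)&\leq M2^R|B_R|\qquad\text{for }R=1,2,\dots,\label{G1}\\
\pi_p^*(\mathbf 1_{\{v_i>0\}}\mu_i)(B_1\times K)&\leq M\delta,\label{G2}\\
\pi_p^*\nu_i\big(B_\rho\times B_{\kappa_E}(q(p),\rho)\big)&\leq M\rho^{2n}.\label{G3}
\end{align}
By \eqref{measure}, \eqref{fubini} and \eqref{contact}, the $\mu_i$-integrals of the three left sides are at most $C|B_R|$, $C\delta$ and $C\rho^{2n}$. Here $C$ does not depend on $R$, $\delta$ or $\rho$. By Markov's inequality, the three conditions remove a set of measure at most $3C/M$. We fix $M$ so that this is at most $\epsilon/2$.

By \eqref{measure}, $\pi_p^*\mu_i(B_1\times K)\geq c_0>0$ for large $i$. We fix $\delta<\frac1{2nA}$ with $M\delta\leq c_0/2$, and we put $b=3n^3/\delta$. The radius $\rho$ will be fixed in Step 3.

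\emph{Step 2: weak limits.} Let $p_i\in G_i$. Pass to a subsequence along which $\xi(p_i)$ converges and $q(p_i)\to e\in\bar K$. A tilde will denote pull-back by $\pi_i$. Let $\omega_0$ be the sum of the Euclidean form on $\C^m$ and $\kappa_E$. By \eqref{theta},
\begin{equation}\label{theta_chart}
\tilde\theta_j=\frac{1}{4\cosh^2\xi_j}\cdot\frac{\ii}{2\pi}\,d\zeta_j\wedge d\bar\zeta_j\qquad(j\leq m),
\end{equation}
and $0<\xi_j<1$. So on each compact subset of $\C^m\times E^\circ$ we have $\tilde\theta+\tilde\kappa\geq c\,\omega_0$ for large $i$, with an absolute constant $c$.

By \eqref{G1}, after passing to a subsequence, $\tilde\omega_i$ and $\tilde\eta_i$ converge weakly to closed positive currents $\omega_\infty$ and $\eta_\infty$ on $\C^m\times E^\circ$. These have finite $\omega_0$-mass on each $B_R\times E^\circ$. They are invariant under $\ii\,\R^m$, because the periods of $\pi_i$ tend to zero.

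We claim that $\tilde v_i$ is bounded in $L^1_{\rm loc}$ along a subsequence. Cover $\C^m\times E^\circ$ by countably many small coordinate balls. On each ball, the mass bounds give psh potentials $u_i$ for $\tilde\omega_i$ and $u_i'$ for $\tilde\eta_i$ that are bounded in $L^1$ and bounded above. Then $\tilde v_i=u_i-u_i'+f_i$ with $f_i$ pluriharmonic. Since $\tilde v_i\geq0$, the negative part of $f_i$ is bounded in $L^1$, so $f_i$ is locally bounded below.

By Harnack's inequality and a diagonal argument, we may assume that on each ball $f_i$ either is locally bounded or tends to $+\infty$ locally uniformly. Accordingly $\tilde v_i$ either is bounded in $L^1_{\rm loc}$ or tends to infinity in measure. Overlapping balls are in the same case, so by connectedness all balls are. By \eqref{G2}, $\tilde v_i$ vanishes on a subset of $B_1\times K$ whose measure is bounded below. This excludes the second case and proves the claim.

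Thus on each ball $\psi_i=u_i-\tilde v_i$ is a psh potential of $\tilde\eta_i$, and we may assume that it converges in $L^1_{\rm loc}$ to a potential of $\eta_\infty$.

\emph{Step 3: the set $Z^\circ$.} By the Skoda--El Mir theorem, the extension of $\eta_\infty$ by zero is a closed positive current on $\C^m\times E$. By Siu's theorem, the set where its Lelong number is at least $1/b$ is a proper analytic subset. (See \cite[Chapter III]{Dem} for both results.) This set is invariant under $\ii\,\R^m$, hence under $\C^m$ by the identity theorem. So it equals $\C^m\times\Sigma$ for a proper algebraic subset $\Sigma\subset E$. Put $Z^\circ=E^\circ\setminus\Sigma$.

By \eqref{G3} and the monotonicity of mass ratios, the Lelong number of $\eta_\infty$ at $(0,e)$ is at most $CM\rho^2$, where $C$ depends only on $n$ and $(E,\kappa_E)$. We fix $\rho$ so that $CM\rho^2<1/b$. This choice does not depend on the points $p_i$, and it gives $e\in Z^\circ$.

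\emph{Step 4: regularity.} Fix a point of $\C^m\times Z^\circ$. By (A), the functions $e^{b\tilde v_i}=e^{bu_i}e^{-b\psi_i}$ are bounded in $L^1$ near this point. By Lemma \ref{charts}(b), $\sum_{j>m}\tilde\theta_j$ is a fixed K\"ahler form on $E^\circ$. Together with \eqref{theta_chart}, this shows that $\omega_0\leq C\tilde\theta$ near the point. By Lemma \ref{charts}(c), the ratio $\tilde\omega_i^n/\omega_0^n$ converges smoothly to a positive function. Therefore \eqref{trace} gives
\[
\tr_{\omega_0}\tilde\omega_i\leq\frac{\tilde\omega_i^n}{\omega_0^n}\big(\tr_{\tilde\omega_i}\omega_0\big)^{n-1}\leq C\,e^{3(n-1)\tilde v_i/\delta}.
\]
By the choice of $b$, the right side is bounded in $L^{n^2}$. Now (B) bounds $\tr_{\omega_0}\tilde\omega_i$ on a smaller neighborhood.

The Ricci-flat K\"ahler metrics $\tilde\omega_i$ are thus uniformly equivalent to $\omega_0$ there, and the local higher order estimates \cite{SW12} bound all their derivatives. This proves (ii). Statement (iii) follows from \eqref{G1}.
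\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_curv}]
Suppose that no constant works for some $n,V,\epsilon$, and let $(X_i,L_i)$ violate the conclusion with $C=i$. Apply Proposition \ref{convergence} with $\epsilon/2$. For large $i$ there is $p_i\in G_i$ such that $|{\rm Rm}|>i$ somewhere in $B(p_i,1/i)$. Along a subsequence, $\pi_i^*\omega_i$ converges smoothly to a K\"ahler metric near $(0,e)$. Short paths from $p_i$ lift under $\pi_i$, so the curvature is uniformly bounded on a ball of fixed radius about $p_i$. This is a contradiction.
\end{proof}

\section{Product structure of the limits}\label{sec_product}

In this section we finish the proof of Theorem \ref{thm_structure}. As in the work of Cheeger and Colding \cite{CC96}, the splitting comes from functions with small Hessian in $L^2$. We construct them globally on $X_i$, so we need no control of the metric near $E\setminus Z^\circ$.

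\subsection{Splitting}
We start with a standard construction of cutoff functions.

\begin{lemma}\label{cutoff}
Let $(Y,\kappa)$ be a projective K\"ahler manifold of dimension $d\geq1$. Let $\omega'$ be a K\"ahler form on a dense Zariski open set $Y^\circ$ with $\int_{Y^\circ}\kappa\wedge\omega'^{\,d-1}<\infty$. Then there are $\gamma_k\in C_c^\infty(Y^\circ,[0,1])$ such that $\gamma_k\to1$ almost everywhere and $\int|\nabla\gamma_k|_{\omega'}^2\,\omega'^{\,d}\to0$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a nonzero holomorphic section of a Hermitian line bundle that vanishes on $Y\setminus Y^\circ$, with $u=\log|\sigma|^2\leq0$. Then $-\ddc u\leq C\kappa$. The function $(u+2k)_+$ has compact support in $Y^\circ$, so integration by parts gives
\[
\int_{\{u>-2k\}}du\wedge{\rm d^c}u\wedge\omega'^{\,d-1}=-\int(u+2k)_+\,\ddc u\wedge\omega'^{\,d-1}\leq Ck.
\]
Take $\gamma_k=\gamma(u/k)$, where $\gamma:\R\to[0,1]$ is smooth, vanishes on $(-\infty,-2]$ and equals $1$ on $[-1,\infty)$. Its energy is $O(1/k)$.
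\end{proof}

For each $E$ and each $j\leq m$, consider the bounded function
\[
F_j=\sqrt{T_j}\,\tanh\big(T_j^{-1}\log|z_j|\big)\qquad\text{on }X_i\setminus D.
\]

\begin{lemma}\label{heat}
There are $\hat F_j\in C^\infty(X_i)$ such that
\[
\int_{X_i}\big(|\hat F_j-F_j|+|\nabla^2\hat F_j|^2\big)\,d\mu_i\leq CT_j^{-1/4}.
\]
\end{lemma}

\begin{proof}
Write $F=F_j$ and $T=T_j$. By \eqref{theta} with $\beta=1/T$,
\[
\tfrac{\ii}{2\pi}\,\partial F\wedge\bar\partial F\leq\theta_j,\qquad \pm\ddc F\leq2T^{-1/2}\theta_j.
\]
Also $\int\tr_{\omega_i}\theta_j\,d\mu_i\leq nA$. So, with norms taken on $X_i\setminus D$ with respect to $\mu_i$,
\[
\|\nabla F\|_{L^2}\leq C,\qquad\|\Delta F\|_{L^1}\leq CT^{-1/2}.
\]
Since $F$ is bounded, Lemma \ref{cutoff} applied to $X_i\setminus D$ shows that $F\in W^{1,2}(X_i)$ and that its distributional Laplacian on $X_i$ is the $L^1$ function $\Delta F$.

Let $\hat F=e^{s\Delta}F$ with $s=T^{1/4}$. The heat semigroup contracts $L^1$, so
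\[
\|\hat F-F\|_{L^1}\leq s\|\Delta F\|_{L^1}\leq CT^{-1/4}.
\]
Since $X_i$ is Ricci-flat, Bochner's formula and the spectral theorem give
\[
\|\nabla^2\hat F\|_{L^2}^2=\|\Delta\hat F\|_{L^2}^2\leq s^{-1}\|\nabla F\|_{L^2}^2\leq CT^{-1/4}.\qedhere
\]
\end{proof}

We now define the sets $G_i$ of Theorem \ref{thm_structure} by applying Proposition \ref{convergence} to
\begin{equation}\label{aux}
\nu_i'=\kappa\wedge\omega_i^{n-1}+\sum_E\sum_{j=1}^mT_j^{1/4}\big(|\hat F_j-F_j|+|\nabla^2\hat F_j|^2\big)\mu_i.
\end{equation}
Let $p_i\in G_i$, and take the subsequence given by the proposition. Part (i) of Theorem \ref{thm_structure} follows from the next statement.

\begin{proposition}\label{splitting}
We have $\omega_\infty=\ii\sum g_{jk}\,d\zeta_j\wedge d\bar\zeta_k+\omega_Z$, where $(g_{jk})$ is a constant real positive definite matrix and $\omega_Z$ is a K\"ahler form on $Z^\circ$. Moreover $\omega_Z^{n-m}=c\,|\Omega_E|^2$ and $\int_{Z^\circ}\tr_{\omega_Z}\kappa_E\,|\Omega_E|^2<\infty$.
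\end{proposition}

\begin{proof}
Write $\zeta_j=x_j+\ii\,y_j$.

\emph{Step 1: the forms $d\zeta_j$ are parallel.} The functions $F_j\circ\pi_i-F_j(p_i)$ converge locally uniformly to a positive multiple of $x_j$. By Proposition \ref{convergence}(iii) and \eqref{aux}, the functions $\hat F_j\circ\pi_i-F_j(p_i)$ have the same limit in $L^1_{\rm loc}$, and their Hessians tend to zero in $L^2_{\rm loc}$. The metrics converge smoothly on $\C^m\times Z^\circ$, so $\nabla^2x_j=0$ for $\omega_\infty$. Since $\omega_\infty$ is K\"ahler, $d\zeta_j$ is parallel.

Let $V_j$ be the $(1,0)$ vector fields that are orthogonal to the slices $\{\zeta\}\times Z^\circ$ and satisfy $d\zeta_k(V_j)=\delta_{jk}$. They are parallel, hence holomorphic. Write $V_j=\partial/\partial\zeta_j+Y_j$. The field $Y_j$ is holomorphic, tangent to the slices and invariant under $\ii\,\R^m$. So it is a vector field on $Z^\circ$ that does not depend on $\zeta$.

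By Fatou's lemma and the first term of \eqref{aux},
\begin{equation}\label{finite_trace}
\int_{B_1\times Z^\circ}\tr_{\omega_\infty}\kappa_E\;\omega_\infty^n<\infty.
\end{equation}
As $V_j$ has constant length, $|Y_j|^2_{\kappa_E}\leq C\,\tr_{\omega_\infty}\kappa_E$. Hence
\begin{equation}\label{Y_L2}
\int_{Z^\circ}|Y_j|^2_{\kappa_E}\,|\Omega_E|^2<\infty.
\end{equation}

\emph{Step 2: periods.} Let $\phi_j$ be the contraction of $\omega_\infty$ with $\partial/\partial y_j$. It is closed, because $\partial/\partial y_j$ preserves $\omega_\infty$. Let $\Gamma$ be a loop in $\{0\}\times Z^\circ$. The map $\pi_i$ sends the product of $\Gamma$ with the segment $0\leq y_j\leq2\pi/\sqrt{T_j}$ to a closed torus in $X_i$. The integral of $\omega_i$ over this torus equals
\[
\frac{2\pi}{\sqrt{T_j}}\Big(\int_\Gamma\phi_j+o(1)\Big).
\]
It is an integer and tends to zero, so it vanishes for large $i$. Hence $\int_\Gamma\phi_j=0$, and the restriction of $\phi_j$ to $\{0\}\times Z^\circ$ is $df_j$ for some function $f_j$. The same argument, applied to the tori spanned by $y_j$ and $y_k$, gives
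\begin{equation}\label{isotropic}
\omega_\infty(\partial/\partial y_j,\partial/\partial y_k)=0.
\end{equation}

\emph{Step 3: $Y_j=0$.} We may assume $m<n$. Let $P=Y_j+\bar Y_j$. The component of $\partial/\partial y_j$ tangent to the slice $\{0\}\times Z^\circ$ is $-JP$. So $P$ is the gradient of $f_j$ for the induced metric on the slice.

Both $V_j+\bar V_j$ and $\partial/\partial x_j$ preserve the volume form $\omega_\infty^n$. Thus $P$ preserves $|\Omega_E|^2$. Let $\gamma_k$ be the cutoff functions of Lemma \ref{cutoff} on $Z^\circ$ for $\omega'=\kappa_E$. Then
\[
\int\gamma_k\frac{|\nabla f_j|^2}{1+f_j^2}\,|\Omega_E|^2=\int\gamma_k\,P(\arctan f_j)\,|\Omega_E|^2=-\int\arctan(f_j)\,P(\gamma_k)\,|\Omega_E|^2 .
\]
The right side tends to zero by \eqref{Y_L2} and the Cauchy--Schwarz inequality, since $|\Omega_E|^2\leq C\kappa_E^{n-m}$. So $f_j$ is constant and $Y_j=0$.

The fields $\partial/\partial\zeta_j$ are therefore parallel and orthogonal to the slices. This gives the product form, and $(g_{jk})$ is real by \eqref{isotropic}. The last two assertions follow from Proposition \ref{convergence}(ii) and \eqref{finite_trace}.
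\end{proof}

\subsection{Gromov--Hausdorff convergence}

\begin{proof}[Proof of Theorem \ref{thm_structure}]
It remains to prove (ii). Let $\cR=\R^m\times Z^\circ$ be the Riemannian quotient of $(\C^m\times Z^\circ,\omega_\infty)$ by $\ii\,\R^m$. It is the product of a Euclidean space with $(Z^\circ,\omega_Z)$, and $Z^\circ$ has finite volume. Let $d_\cR$ be its length metric, and let $o=(0,e)$.

Over each relatively compact open subset of $\cR$, the map $\pi_i$ identifies an open subset of $X_i$ with a torus bundle. The fibers have diameter tending to zero, and the metric is asymptotic to the product metric. The push-forward of $\hat\mu_i=\sqrt{T_1\cdots T_m}\,\mu_i$ converges to a positive multiple of the Riemannian measure of $\cR$.

A path that leaves the bundle over a small ball $B_\cR(a,4\rho)$, starting over $B_\cR(a,\rho)$, has length at least $3\rho-o(1)$. In particular, small metric balls about $p_i$ lie in the bundle, and their $\hat\mu_i$-measures are bounded above and below.

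By the Bishop--Gromov inequality, a subsequence of $(X_i,\omega_i,\hat\mu_i,p_i)$ converges in the pointed measured Gromov--Hausdorff sense to a proper space $(X_\infty,d,\vol)$ whose measure has full support. The bound on paths shows that $\cR$ embeds in $X_\infty$ as an open subset, by a local isometry that preserves the measure up to a constant factor.

The limit $X_\infty$ is an ${\rm RCD}(0,\infty)$ space \cite{GMS15}. So it has the Sobolev-to-Lipschitz property \cite[Theorem 6.2]{AGS14}: a function in $W^{1,2}(X_\infty)$ whose weak gradient is at most $1$ has a $1$-Lipschitz representative.

Let $f$ be a bounded function on $\cR$ that is $1$-Lipschitz for $d_\cR$ and vanishes when the $\R^m$-coordinate $x$ is large. By Proposition \ref{splitting}, Lemma \ref{cutoff} applies to $\omega_Z$. (If $m=n$, take $\gamma_k=1$.) The functions $f\gamma_k$ have compact support in $\cR$, so their extensions by zero are Lipschitz on $X_\infty$. They converge in $L^2$ to $f\mathbf 1_\cR$. Their slopes are at most $\mathbf 1_{{\rm supp}f}+|f||\nabla\gamma_k|$, and the second term tends to zero in $L^2$. Hence $f\mathbf 1_\cR$ lies in $W^{1,2}(X_\infty)$ with weak gradient at most $1$. We conclude:
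\begin{quote}
$f$ extends to a $1$-Lipschitz function on $X_\infty$ that vanishes almost everywhere outside $\cR$.
\end{quote}

First take $f=(R-|x|)_+$. The extension is positive on $B(o,R)$, so $B(o,R)\setminus\cR$ has measure zero. As $R$ is arbitrary, $\cR$ has full measure and is dense. Next take $f=(R-d_\cR(a,\cdot))_+$ for $a\in\cR$ and large $R$. This gives $d_\cR\leq d$ on $\cR$, and the reverse inequality holds for any local isometry. So $X_\infty$ is the completion $\R^m\times Z$ of $\cR$.

Finally, suppose that $Z$ is unbounded. For large $R$ choose $e_R\in Z^\circ$ at distance $2R$ from $e$. The Bishop--Gromov inequality gives
\[
cR^m\leq\vol\,B(o,R)\leq3^{2n}\,\vol\,B\big((0,e_R),R\big)\leq CR^m\int_{Z^\circ\setminus B(e,R)}|\Omega_E|^2 .
\]
The last integral tends to zero as $R\to\infty$, which is a contradiction. So $Z$ is bounded, and it is compact because $X_\infty$ is proper.
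\end{proof}

\section{Special Lagrangian fibrations}\label{sec_SYZ}

We now prove Theorem \ref{thm_SYZ}. We perturb flat tori by McLean's method \cite{McL98}, as Zhang \cite{Zha17} and Li \cite{Li23} do. The circles may have very different lengths, so we include a proof whose constants do not depend on the lattice. For a real positive definite matrix $g$, put
\[
\omega_g=\ii\sum g_{jk}\,d\zeta_j\wedge d\bar\zeta_k=2\sum g_{jk}\,dx_j\wedge dy_k.
\]

\begin{lemma}\label{slag}
For each $\Lambda\geq1$ there are $\epsilon_0,\rho_0,C>0$, depending only on $n$ and $\Lambda$, with the following property. Let $\mathbb T=\prod_{j=1}^n\R/b_j\mathbb Z$ with $0<b_j\leq1$, and let $\Lambda^{-1}\leq g\leq\Lambda$. On $\{x+\ii\,y:|x|<2,\ y\in\mathbb T\}$, let $\omega$ be an exact K\"ahler form and let $\Omega=h\,d\zeta_1\wedge\dots\wedge d\zeta_n$ be holomorphic, with
\[
\epsilon':=\|\omega-\omega_g\|_{C^3}+\|h-1\|_{C^3}\leq\epsilon_0 .
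\]
Then for each $a\in\R^n$ with $|a|<3/2$ there is a unique $f_a:\mathbb T\to\R^n$, with mean zero and $\|f_a\|_{C^{1,1/2}}\leq\rho_0$, whose graph $\{x=a+f_a(y)\}$ is special Lagrangian. Its phase does not depend on $a$. The map $(a,y)\mapsto f_a(y)$ is smooth and has $C^1$ norm at most $C\epsilon'$.
\end{lemma}

\begin{proof}
All H\"older norms are taken on the universal cover $\R^n$. The graphs are homologous to each other, so the only possible phase is the argument $\vartheta$ of $\int_{\{x=0\}}\Omega$. Let $\Psi(a,f)$ be the pull-back of the pair $(\omega,{\rm Im}(e^{-\ii\vartheta}\Omega))$ by $y\mapsto a+f(y)+\ii\,y$. For $f\in C^{1,1/2}$ small and of mean zero, $\Psi(a,f)$ lies in the Banach space of pairs consisting of an exact $2$-form and an $n$-form with integral zero, both of class $C^{1/2}$.

For the flat data $\omega=\omega_g$ and $h=1$, we have $\Psi(a,0)=0$. Up to constant factors, the derivative in $f$ is then
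\[
f\longmapsto(d\phi,\,d^*\phi\cdot dy_1\wedge\dots\wedge dy_n),\qquad\phi=\sum g_{jk}f_j\,dy_k,
\]
where $d^*$ refers to the flat metric $g$ on $\mathbb T$. By Hodge theory this is an isomorphism.

Its inverse is bounded in terms of $n$ and $\Lambda$ only. Indeed, every nonzero Fourier frequency of $\mathbb T$ has length at least $2\pi$. So the mean square of $\phi$ is at most a constant times the mean square of $(d\phi,d^*\phi)$. By periodicity, this bounds the $L^2$ norm of $\phi$ on every ball of radius $2$ in $\R^n$ by $C\|(d\phi,d^*\phi)\|_{C^0}$. The interior Schauder estimate then bounds $\|\phi\|_{C^{1,1/2}}$.

For general data, $\|\Psi(a,0)\|\leq C\epsilon'$. The derivative of $\Psi$ at $(a,f)$ differs from the flat derivative at $(a,0)$ by at most $C(\epsilon'+\|f\|_{C^{1,1/2}})$. The contraction mapping theorem gives existence, uniqueness and the $C^1$ bound. Smoothness follows from elliptic regularity.
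\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_SYZ}]
Suppose that the conclusion fails for the fibers $X_i$ over a sequence of points of $S$ tending to $s_0$. Carry out the reduction of Section \ref{sec_charts} with $\bar S$ in place of the Hilbert scheme. A general curve through $0\in\mathbb B$ maps to a curve through $s_0$, so $m=n$ by Lemma \ref{charts}. Each $E$ is then a point.

Let $G_i$ be the sets of Theorem \ref{thm_structure} for $\epsilon/2$. For $p\in G_i$, let $g^p$ be the real part of the coefficient matrix of $\pi_p^*\omega_i$ at $0$. By Propositions \ref{convergence} and \ref{splitting}, every sequence $p_i\in G_i$ has a subsequence along which $\pi_{p_i}^*\omega_i$ converges smoothly on $\C^n$ to some $\omega_g$. It follows that there is $\Lambda$ with $\Lambda^{-1}\leq g^p\leq\Lambda$ for all large $i$ and all $p\in G_i$. By periodicity it also follows that
\[
\sup_{p\in G_i}\big\|\pi_p^*\omega_i-\omega_{g^p}\big\|_{C^3(\{|x|\leq2\})}\longrightarrow0.
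\]
The periods of $\omega_i$ on the $2$-tori in $\pi_p\{|x|<2\}$ are integers that tend to zero, so $\omega_i$ is exact on this set for large $i$. By Lemma \ref{charts}(c), a constant multiple of $\Omega_i$ satisfies the remaining hypothesis of Lemma \ref{slag}. So the lemma applies around every $p\in G_i$, with $b_j=2\pi/\sqrt{T_j}$ and $\epsilon'\to0$.

Fix $E$, and use the coordinates $x_j+\ii\,y_j=T_j^{-1/2}\log z_j$ on $U_i^E$. The charts $\pi_p$ differ from these by translations. Let $\mathcal B_i\subset\R^n$ be the union of the open unit balls centered at the points $x(p)$ with $p\in G_i\cap U_i^E$. For each $a\in\mathcal B_i$ we obtain a special Lagrangian torus $\{x=a+f_a(y)\}$. By uniqueness, it does not depend on the point $p$ used to construct it.

The map $(a,y)\mapsto(a+f_a(y),y)$ differs from the identity by $o(1)$ in $C^1$. So it is a local diffeomorphism, and it is injective on the family attached to any one $p$. If two of the tori meet, their parameters differ by $o(1)$. They then belong to one such family, and hence coincide. The map is therefore an open embedding of $\mathcal B_i\times\mathbb T$ into $U_i^E$.

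Its image contains $G_i\cap U_i^E$. Indeed, for fixed $y$ the map $a\mapsto a+f_a(y)$ is close to the identity on the unit ball about $x(p)$, so it takes the value $x(p)$. Taking the disjoint union over $E$, we obtain an open set that contains $G_i$ and is fibered by special Lagrangian tori. For large $i$ its measure exceeds $1-\epsilon$, which contradicts the choice of $X_i$.
\end{proof}

\end{document}
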